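\documentclass[reqno]{amsart}
\usepackage[left=3.1cm, right=3.1cm, bottom=4cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\hh}{\widehat{h}}
\newcommand{\Kab}{K^{\rm ab}}
\newcommand{\Kcyc}{K^{\rm cyc}}
\newcommand{\Fr}{\mathrm{Fr}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Bounded height over abelian extensions]{Points of bounded height on abelian varieties\\ over abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an abelian variety over a number field $K$ has, modulo torsion, only finitely many points of bounded N\'eron--Tate height over the maximal abelian extension of $K$. In particular, an elliptic curve over $\Q$ has only finitely many points of bounded height over the field generated by all roots of unity. This strengthens the height gap of Baker and Silverman (2004) to a Northcott property. The proof rests on a quantitative equidistribution estimate, applied at many primes at once.
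\end{abstract}

\maketitle

\section{Introduction}
This paper treats a finiteness question in Diophantine geometry by means of quantitative equidistribution. Let $K$ be a number field, $\Kab$ its maximal abelian extension, and $\Kcyc \subset \Kab$ the extension generated by all roots of unity. Let $A$ be an abelian variety over $K$. Baker and Silverman \cite{BS} proved that the points of $A(\Kab)$ of sufficiently small N\'eron--Tate height are torsion points. We show that, however large the bound on the height, the points below it fall into finitely many classes modulo torsion. To our knowledge, this was open even for a single elliptic curve over $\Q$.

\smallskip

Earlier work follows two lines. The first concerns height gaps over $\Kab$. It began with Amoroso and Dvornicich \cite{AD} and Amoroso and Zannier \cite{AZ} for the multiplicative group, and continued with Baker \cite{Ba} and Silverman \cite{Si} for elliptic curves. The paper \cite{BS} is the closest to ours, and a dynamical analogue is due to Ferraguti and Pagano \cite{FP}. These results describe the points below one small threshold. The second line, started by Bombieri and Zannier \cite{BZ}, concerns infinite extensions of $\Q$ with only finitely many elements of bounded height. We refer to \cite{Wi} for a survey, to \cite{NP} for recent work on extensions of finite exponent, and to \cite{Hu, MS} for elliptic curves and abelian varieties. The fields $\Kcyc$ and $\Kab$ are not of this kind, so any finiteness over them must come from the geometry of $A$.

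\smallskip

We use the Frobenius and inertia congruences of \cite{AD, AZ, BS}. As in \cite{BZ}, we seek a gain of order $(\log p)/p$ from each prime $p$ and then add the gains. There are two obstacles. Each congruence relates a point to a different conjugate, and these conjugates may satisfy algebraic relations that we do not control. Moreover, the points may be ramified at all the primes under consideration, with unbounded ramification indices, and then the Frobenius congruences are too weak to be used.

\subsection{Background} Put $\kappa = [K:\Q]$, $g = \dim A \geq 1$ and $G = {\rm Gal}(\Kab/K)$. Fix a symmetric very ample line bundle $L$ on $A$ and a corresponding embedding $A \subset \PP^N_K$ that sends the origin to $(1:0:\ldots:0)$. The N\'eron--Tate height $\hh$ attached to $L$ is a Galois invariant, positive definite quadratic form on $A(\ov{K}) \otimes \Q$. The sets of bounded height do not depend on $L$. A subset of $A(\ov{K})$ is \emph{finite modulo torsion} if its image in $A(\ov{K}) \otimes \Q$ is finite. The main result of \cite{BS} reads as follows.

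\begin{theorem}[Baker--Silverman]\label{ThmBS}
There is $c_0 = c_0(A,K,L) >0$ such that $\hh(P) \geq c_0$ for every non-torsion point $P \in A(\Kab)$.
\end{theorem}

Let $\mc{P}$ be the set of primes $\p$ of $K$, of odd residue characteristic $p$, such that $K_\p = \Q_p$ and the closure $\mc{A}$ of $A$ in $\PP^N_{\mc{O}_K}$ is an abelian scheme at $\p$. It contains all but finitely many primes of degree one. Hence
\begin{equation}\label{diverge}
\sum_{\p \in \mc{P}} c_\p = \infty, \qquad \text{where} \quad c_\p := \frac{\log p}{p}.
\end{equation}
For $\p \in \mc{P}$ and $x,y \in A(\C_p)$, take coordinates with $\max_i |x_i| = \max_i|y_i| = 1$ and set
\begin{equation*}
\lambda_\p(x) := -\log \max_{i \geq 1} |x_i|, \qquad \lambda_\p^{(a)}(x,y) := -\log \max_{i,j} \big|x_i^a y_j - x_j^a y_i\big| \quad (a \in \{1,p\}).
\end{equation*}
These measure proximity to the origin, to the diagonal ($a=1$), and to the graph of Frobenius ($a=p$). For $\delta>0$ let
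$$\Lambda(\p, \delta) := \big\{P \in A(\Kab) \,:\, \lambda_\p(\iota P) \geq \delta \ \text{for every $K$-embedding } \iota: \Kab \to \C_p\big\}.$$
This is an intersection of kernels of reduction, and it is a $G$-stable subgroup of $A(\Kab)$.

\subsection{Points of bounded height} We first state the main theorem with its consequences, and then the special case from which it is deduced.

\subsubsection{The Northcott property} Our main result is the following.

\begin{theorem}\label{ThmMain}
Let $A$ be an abelian variety over a number field $K$. For every $H>0$, the set
$$\big\{P \in A(\Kab) \,:\, \hh(P) \leq H\big\}$$
is finite modulo torsion.
\end{theorem}

\noindent{\sc Remark:} The group $A(\Kab)$ can have infinite rank, as it does for every elliptic curve over $K=\Q$; see \cite{FJ}. Our proof is by contradiction and gives no bound for the number of classes.

\begin{corollary}\label{CorCyc}
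For every $H>0$, only finitely many $P \in A(\Kcyc)$ satisfy $\hh(P) \leq H$. The same holds for $A(\Kab)$ if $A$ has no non-zero abelian subvariety with complex multiplication over $K$.
\end{corollary}

This determines which curves have the Northcott property over $\Kcyc$.

\begin{corollary}\label{CorCurves}
Let $Y$ be a smooth, projective, geometrically irreducible curve over $K$. Then every subset of $Y(\Kcyc)$ of bounded height is finite if and only if $Y$ has positive genus.
\end{corollary}

For comparison, the work of Dvornicich and Zannier \cite{DZ} gives finiteness for one particular kind of subset of bounded height, namely the points of $Y(\Kcyc)$ at which a given non-constant function takes a root of unity as its value.

\subsubsection{Points in a kernel of reduction} Most of the paper is devoted to the next statement.

\begin{theorem}\label{ThmKer}
Let $\q \in \mc{P}$, $\delta >0$ and $H>0$. Only finitely many $P \in \Lambda(\q,\delta)$ satisfy $\hh(P) \leq H$.
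\end{theorem}

The proof goes as follows. From an infinite sequence of such points we form tuples of conjugates and take their Zariski closure $V$. A theorem of Ikoma \cite{Ik} provides a polarization of $V$ that imitates the heights along the sequence; this use of duality follows Balla\"y \cite{Bal}, Qu and Yin \cite{QY}, and Szachniewicz \cite{Sz}. The arithmetic Hodge index theorem then bounds a sum of local energies by twice the height, \emph{independently of $V$}. This is an equidistribution estimate in the spirit of \cite{BP, FR}, obtained by perturbing metrics as in \cite{SUZ}. By \eqref{diverge}, the energy is much smaller than $c_\p$ at many primes. At such a prime, a congruence forces two linear combinations of conjugates to be close as maps $V \to A$. The condition at $\q$ shows that a combination close to a non-constant integral one has height bounded below. We contradict this with the Weil bounds in the unramified case, and with a telescoping sum of heights in the ramified case.

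\subsection{Appendix} Appendix \ref{App} proves two auxiliary lemmas in the form that we need. They are the congruences of \cite{AD, AZ, BS} and the consequence of Ikoma's theorem mentioned above.

\subsection{Conventions} On $\C_p$ we take $|p| = 1/p$. We use Zhang's adelic line bundles and their intersection numbers \cite{Zh}, written additively and with rational coefficients. Heights are absolute, geometric degrees are taken over $K$, and arithmetic degrees over $\Z$. For $\p \in \mc{P}$, we write $\Fr$ for the Frobenius endomorphism of the reduction $\mc{A}_\p$ and $\Phi_\p \in \Z[X]$ for its characteristic polynomial. Thus $\Phi_\p(\Fr) = 0$, and the roots of $\Phi_\p$ have modulus $\sqrt{p}$. Consequently,
\begin{equation}\label{Psi}
\Psi_\p(X) := \frac{\Phi_\p(X)}{\Phi_\p(0)} = \sum_{j=0}^{2g} \psi_j X^j \quad \text{has} \quad \psi_0 = 1, \quad |\psi_j| \leq \binom{2g}{j} p^{-j/2}.
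\end{equation}

\section{Consequences of the Hodge index theorem}\label{SecHodge}

\subsection{Local Galois groups}\label{SecGal} Let $\p \in \mc{P}$. By the local Kronecker--Weber theorem, every $K$-embedding $\iota: \Kab \to \C_p$ takes values in $\Q_p^{\rm ab} = \Q_p^{\rm ur}(\mu_{p^\infty})$. Restriction gives a homomorphism ${\rm Gal}(\Q_p^{\rm ab}/\Q_p) \to G$, which does not depend on $\iota$ because $G$ is abelian.

Let $\sigma_\p \in G$ be the image of the automorphism that acts as Frobenius on $\Q_p^{\rm ur}$ and fixes $\mu_{p^\infty}$. For $k \geq 0$, let $\tau_{\p,k} \in G$ be the image of a topological generator of ${\rm Gal}\big(\Q_p^{\rm ab}/\Q_p^{\rm ur}(\mu_{p^k})\big)$. This group is $\Z_p^\times$ or $1 + p^k\Z_p$, hence procyclic. The \emph{level} at $\p$ of a point $P \in A(\Kab)$ is the least $k \geq 0$ with $\tau_{\p,k}P = P$. Equivalently, it is the least $k$ such that $\iota P$ is defined over $\Q_p^{\rm ur}(\mu_{p^k})$. The level of a point of $\Z[G]P$ is at most the level of $P$.

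\subsection{Setup} Until the end of Section \ref{SecKer} we assume that Theorem \ref{ThmKer} fails. Thus there are distinct points $P_n \in \Lambda(\q,\delta)$, $n \geq 1$, with $\hh(P_n) \leq H$. Let $q$ be the residue characteristic of $\q$. After decreasing $\delta$, we may assume that $\delta/\log q \in \Q$. Fix a non-principal ultrafilter on the positive integers. The words ``almost all $n$'' and all limits in $n$ refer to it.

We divide the primes $\p \in \mc{P}$ with $p \neq q$ into two classes.
\begin{itemize}
\item We put $\p \in \mc{P}_{\rm ur}$ if $P_n$ has level $0$ at $\p$ for almost all $n$. In this case $a_\p := p$ and $\gamma_{\p,n} := \sigma_\p$.
\item Otherwise we put $\p \in \mc{P}_{\rm ram}$. In this case $a_\p := 1$ and $\gamma_{\p,n} := \tau_{\p,k-1}$, where $k$ is the level of $P_n$ at $\p$ (take $\gamma_{\p,n} := 1$ when $k=0$). Note that $\gamma_{\p,n}P_n \neq P_n$ for almost all $n$.
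\end{itemize}
Let $R$ be the polynomial ring over $\Z$ with one variable $X_\p$ for each of these primes. For $\xi \in R$, let $\xi(n) \in \Lambda(\q,\delta)$ be the point obtained by substituting $\gamma_{\p,n}$ for $X_\p$ and applying the result to $P_n$. For $\xi \in R \otimes \Q$ we obtain in the same way $\xi(n) \in A(\Kab) \otimes \Q$. Set
$$\hh(\xi) := \lim_n \hh\big(\xi(n)\big).$$
This is a non-negative quadratic form on $R \otimes \Q$. We have $\hh(1) \leq H$, and multiplication by any $X_\p$ preserves $\hh$.

We call $\xi \in R$ \emph{constant} if $\xi(n)$ is the same point for almost all $n$, and \emph{moving} otherwise. The element $1$ is moving. If $\xi$ is moving then so is $X_\p\xi$, since a point has only finitely many conjugates.

\subsection{Test functions} Let $\Xi \subset R \setminus \{0\}$ be a finite set. Let $B$ consist of $1$ and the monomials occurring in the elements of $\Xi$. Let $V$ be the smallest closed $K$-subvariety of $A^B$ that contains
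$$z_n := \big(t(n)\big)_{t \in B}$$
for almost all $n$. Then $V$ is integral, of dimension $r \geq 1$, and each proper closed subset of $V$ misses $z_n$ for almost all $n$. Every $\xi \in \Z B$ defines a morphism $\xi: V \to A$ that sends $z_n$ to $\xi(n)$. Its image has positive dimension if $\xi$ is moving.

Let $\ov{L}$ be $L$ with its canonical adelic metric. It is nef, its height function is $\hh$, and at each $\p \in \mc{P}$ it is induced by the model $(\mc{A}, \mc{O}(1))$. Put $\ov{L}_\xi := \xi^*\ov{L}$ for $\xi \in \Z B$, and extend this to $\Q B$ by $\ov{L}_{\xi/m} := m^{-2}\,\ov{L}_\xi$.

We consider the finite set $\mc{F}$ of the following non-negative functions, on the analytifications of $V$ at $\q$ and at $\p$ respectively:
\begin{align*}
f_{\q,\xi} &:= \max\big\{0,\ \delta - \lambda_\q(\xi)\big\} && \text{for } \xi \in \Xi,\\
f_{\p,\xi} &:= \max\big\{0,\ a_\p c_\p - \lambda_\p^{(a_\p)}(\xi, X_\p \xi)\big\} && \text{for } \xi \in \Xi \text{ and } \p \text{ such that } X_\p\xi \in \Xi.
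\end{align*}
We identify $f \in \mc{F}$ with the trivial line bundle that has $\|1\| = e^{-f}$ at the prime in question and the trivial metric elsewhere. By the inclusion $\xi(n) \in \Lambda(\q,\delta)$ and Lemma \ref{LemCong} in Appendix \ref{App}, each $f \in \mc{F}$ vanishes at all the points $\iota z_n$, for almost all $n$. Hence its height function satisfies
\begin{equation}\label{vanish}
h_f(z_n) = 0 \quad \text{for almost all } n.
\end{equation}

Write $x$ and $y$ for the coordinates of $\xi$ and $X_\p\xi$, and put $a = a_\p$. Then
\begin{align*}
f_{\q,\xi} &= \log \frac{\max\{|x_0|,\ e^{\delta}\max_{i \geq 1}|x_i|\}}{\max_i |x_i|},\\
f_{\p,\xi} &= \log \frac{\max_{i,j}\max\{|x_i^ay_j|,\ e^{ac_\p}|x_i^ay_j - x_j^ay_i|\}}{\max_{i,j} |x_i^ay_j|}.
\end{align*}
The constants $e^\delta$ and $e^{ac_\p}$ are rational powers of $q$ and $p$. Therefore each $f \in \mc{F}$ is induced by a vertical $\Q$-Cartier divisor on some model of $V$. The same formulas show that, at the prime in question, positive multiples of
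\begin{equation}\label{semipos}
\ov{L}_\xi + f_{\q,\xi} \qquad \text{and} \qquad a_\p \ov{L}_\xi + \ov{L}_{X_\p\xi} + f_{\p,\xi}
\end{equation}
are induced by globally generated line bundles on a model.

\subsection{The global estimate} A \emph{polarization} of $V$ consists of a birational morphism $V' \to V$, with $V'$ smooth and projective, and an ample Hermitian line bundle $\ov{D}$ on a normal projective model of $V'$. For integrable adelic line bundles on $V'$, and in particular for those pulled back from $V$, put
\begin{equation}\label{pairings}
\big\langle \ov{M}, \ov{M}' \big\rangle := \frac{\ov{M} \cdot \ov{M}' \cdot \ov{D}^{\,r-1}}{\kappa\, D^r}, \qquad \ell(\ov{M}) := \big\langle \ov{M}, \ov{D}\big\rangle, \qquad d(M) := \frac{M \cdot D^{r-1}}{D^r}.
\end{equation}
The arithmetic Hodge index theorem, in the form of Yuan and Zhang \cite[Theorem 1.3]{YZ}, states that $\langle \ov{M}, \ov{M}\rangle \leq 0$ whenever $\ov{M}$ is integrable and $d(M) = 0$. Apply it to $\ov{M} - d(M)\ov{D}$. Since $\ell(\ov{D}) \geq 0$, we get
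\begin{equation}\label{hodge}
\big\langle \ov{M}, \ov{M}\big\rangle \leq 2\, d(M)\, \ell(\ov{M})
\end{equation}
for every integrable $\ov{M}$.

Write $d(\xi) := d(L_\xi)$. By the theorem of the cube, this is a non-negative quadratic form on $\Q B$. It is positive at every moving $\xi \in \Z B$. For $\xi \in \Q B$ and $\p \in \mc{P}$, including $\p = \q$, define the \emph{local energy}
\begin{equation*}
e_\p(\xi) := \sup_{f,\,s}\ \frac{2s \big\langle \ov{L}_\xi, f \big\rangle + s^2 \langle f,f \rangle}{d(\xi)} \geq 0,
\end{equation*}
where $f$ runs over the elements of $\mc{F}$ at $\p$ and $s$ over $[0,1] \cap \Q$. We put $e_\p(\xi) := 0$ if $d(\xi) = 0$ or if there is no such $f$. The \emph{total energy} is $E(\xi) := \sum_\p e_\p(\xi)$.

\begin{lemma}\label{LemEnergy}
Let $\xi_1, \ldots, \xi_l \in \Q B$ and $w_1, \ldots, w_l \geq 0$. There is a polarization of $V$ for which
$$\sum_{i} w_i\, E(\xi_i) \leq 2 \sum_{i} w_i\, \hh(\xi_i) + 1.$$
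\end{lemma}

\begin{proof}
Take any polarization and any $\xi \in \Q B$. The bundle $\ov{L}_\xi$ is nef and the functions $f \in \mc{F}$ are non-negative, so the numbers $\langle \ov{L}_\xi, \ov{L}_\xi\rangle$, $\ell(\ov{L}_\xi)$ and $\ell(f)$ are non-negative. Functions at different primes are orthogonal. Apply \eqref{hodge} to $\ov{L}_\xi + \sum_\p s_\p f_\p$, with one pair $(f_\p, s_\p)$ for each prime that occurs in $\mc{F}$. Taking suprema, we obtain
\begin{equation}\label{Ebound}
E(\xi) \leq 2\,\ell(\ov{L}_\xi) + 2 \sum_{f \in \mc{F}} \ell(f).
\end{equation}
This also holds, trivially, when $d(\xi)=0$.

Now choose rational numbers $w_i' \geq w_i$ with $\sum_i (w_i' - w_i)\,\hh(\xi_i) \leq 1/4$, and put
$$\ov{M} := \sum_i w_i' \Big(\ov{L}_{\xi_i} + \sum_{f \in \mc{F}} f\Big).$$
By \eqref{vanish}, we have $\lim_n h_{\ov{M}}(z_n) = \sum_i w_i'\,\hh(\xi_i)$. The points $z_n$ have bounded height, so Lemma \ref{LemDual} in Appendix \ref{App} gives a polarization with $\ell(\ov{M}) \leq \sum_i w_i\,\hh(\xi_i) + 1/2$. Finally, \eqref{Ebound} gives $\sum_i w_i E(\xi_i) \leq 2\,\ell(\ov{M})$.
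\end{proof}

\subsection{The local estimates} Fix a polarization and a prime $\p \in \mc{P}$. Choose a normal projective model of $V'$ over the local ring at $\p$, dominating the model of $\ov{D}$, on which the maps $\xi \in \Z B$ extend to $\mc{A}$ and the elements of $\mc{F}$ at $\p$ are induced by vertical divisors. Let $\mc{D}$ be the pull-back of the model of $D$. It is nef on the special fibre. For an irreducible component $W$ of this fibre, of multiplicity $m_W$, put
$$\mu_W(\xi) := \frac{m_W \big(\xi^*\mc{O}(1) \cdot \mc{D}^{r-1} \cdot W\big)}{D^r}.$$
These numbers are the masses of a Chambert-Loir measure \cite{CL}. By the theorem of the cube, $\mu_W$ extends to a non-negative quadratic form on $\Q B$. It vanishes at every $\xi \in \Z B$ that maps $W$ to the origin. For a set $U$ of components we write $\mu_U := \sum_{W \in U}\mu_W$, so that $\mu_U^{1/2}$ is a seminorm.

For $f \in \mc{F}$ at $\p$, let $f(W)$ be the value of $f$ at the absolute value of $K(V)$ defined by $W$. The divisor of $f$ contains $W$ with coefficient $m_W f(W)/\log p$. Hence
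\begin{equation}\label{local}
\sum_W \mu_W(\xi) = d(\xi), \qquad \big\langle \ov{L}_\xi, f\big\rangle = \frac{1}{\kappa}\sum_W f(W)\,\mu_W(\xi).
\end{equation}
The divisor of $f$ is effective, so its intersection with the corresponding bundle in \eqref{semipos} is non-negative. That is,
\begin{equation}\label{selfint}
-\langle f_{\q,\xi}, f_{\q,\xi}\rangle \leq \big\langle \ov{L}_\xi, f_{\q,\xi}\big\rangle, \qquad -\langle f_{\p,\xi}, f_{\p,\xi}\rangle \leq \big\langle a_\p\ov{L}_\xi + \ov{L}_{X_\p\xi},\, f_{\p,\xi}\big\rangle.
\end{equation}

We begin with the prime $\q$. Put $\rho := \delta/(36\kappa)$.

\begin{lemma}\label{LemLower}
Let $\xi \in \Xi$ be moving, and let $\eta \in \Q B$ satisfy $d(\xi - \eta) \leq d(\xi)/4$. Then $E(\eta) \geq \rho$.
\end{lemma}

\begin{proof}
Let $f = f_{\q,\xi}$, and let $U$ be the set of components at $\q$ that $\xi$ maps to the origin. Then $\mu_U(\xi) = 0$, and $f(W) = \delta$ for $W \notin U$. By \eqref{local} and \eqref{selfint}, we have $-\langle f,f\rangle \leq \delta\, d(\xi)/\kappa$. The triangle inequality gives
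$$\mu_{U^c}(\eta)^{1/2} \geq \mu_{U^c}(\xi)^{1/2} - d(\xi - \eta)^{1/2} \geq \tfrac{1}{2}\, d(\xi)^{1/2},$$
so that $\langle \ov{L}_\eta, f\rangle \geq \delta\, d(\xi)/(4\kappa)$. It also gives $0 < d(\eta) \leq 9\,d(\xi)/4$. With $s = 1/4$ we find
\[e_\q(\eta) \geq \frac{4}{9\,d(\xi)}\Big(\frac{1}{8} - \frac{1}{16}\Big)\frac{\delta\, d(\xi)}{\kappa} = \rho. \qedhere\]
\end{proof}

At the other primes, small energy turns a congruence into an approximate linear relation.

\begin{lemma}\label{LemRel}
Let $\xi \in \Xi$ be moving and let $0 < \theta \leq 1/2$.
\begin{itemize}
\item[(i)] Let $\p \in \mc{P}_{\rm ram}$. If $X_\p^j\xi \in \Xi$ and $e_\p(X_\p^j\xi) \leq \theta c_\p/(4\kappa)$ for $j = 0,1$, then
$$d\big((1 - X_\p)\xi\big) \leq 4\theta\, d(\xi).$$
\item[(ii)] Let $\p \in \mc{P}_{\rm ur}$. If $X_\p^j\xi \in \Xi$ and $e_\p(X_\p^j\xi) \leq \theta c_\p/(4\kappa)$ for $0 \leq j \leq 2g$, then
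$$d\big(\Psi_\p(X_\p)\xi\big) \leq 2g(2g+1)\,64^g\,\theta\, d(\xi).$$
\end{itemize}
\end{lemma}

\begin{proof}
We first treat both cases together. Put $a = a_\p$, $\xi' = X_\p\xi$ and $f = f_{\p,\xi}$. Let $U$ be the set of components $W$ at $\p$ on which $\xi' = \xi$ (if $a=1$) or $\xi' = \Fr \circ \xi$ (if $a=p$). Consider the measures $\nu(W) := a\,\mu_W(\xi)$ and $\nu'(W) := \mu_W(\xi')$. Their total masses are $|\nu| = a\,d(\xi)$ and $|\nu'| = d(\xi')$. We claim that
\begin{equation}\label{claim}
\nu = \nu' \ \text{on } U, \qquad (\nu + \nu')(U^c) \leq \theta \max\{|\nu|, |\nu'|\}, \qquad |\nu'| \leq 2|\nu|.
\end{equation}
The first assertion holds because $\Fr^*\mc{O}(1) = \mc{O}(p)$. The third follows from the first two, since $\theta \leq 1/2$.

For the second, put $u := \langle \ov{L}_\xi, f\rangle \geq 0$ and $u' := \langle \ov{L}_{\xi'}, f\rangle \geq 0$. If $W \notin U$, then some $x_i^ay_j - x_j^ay_i$ is a unit at the generic point of $W$ (with normalized coordinates), and so $f(W) = ac_\p$. Therefore \eqref{local} and \eqref{selfint} give
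\begin{equation}\label{twosided}
au + u' \geq \frac{a c_\p}{\kappa}\,(\nu + \nu')(U^c), \qquad -\langle f,f\rangle \leq au + u'.
\end{equation}
If $au \geq u'$, the choice $s = 1/(2a)$ gives $d(\xi)\,e_\p(\xi) \geq u/(2a)$, and hence
$$au + u' \leq 2au \leq 4a\,e_\p(\xi)\,|\nu|.$$
If $au < u'$, the choice $s = 1/2$ gives $d(\xi')\,e_\p(\xi') \geq u'/2$, and hence
$$au + u' \leq 2u' \leq 4\,e_\p(\xi')\,|\nu'|.$$
In either case $au + u' \leq (ac_\p/\kappa)\,\theta\max\{|\nu|,|\nu'|\}$. Together with \eqref{twosided}, this proves \eqref{claim}.

\smallskip

In case (i), the map $\xi - \xi'$ sends every $W \in U$ to the origin. Thus
$$d(\xi - \xi') = \mu_{U^c}(\xi - \xi') \leq 2(\nu + \nu')(U^c) \leq 4\theta\,d(\xi).$$

In case (ii), put $\nu_j(W) := p^{-j}\mu_W(X_\p^j\xi)$ for $0 \leq j \leq 2g$. For $j<2g$, let $U_j$ be the set $U$ attached to the pair $(X_\p^j\xi, X_\p^{j+1}\xi)$. Apply \eqref{claim} to each of these pairs. We get $|\nu_j| \leq 4^g d(\xi)$ for all $j$ and, with $\beta := 4^g\theta\,d(\xi)$,
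$$\nu_j(U_j^c) \leq \beta, \qquad \sum_W |\nu_j(W) - \nu_{j+1}(W)| \leq \beta \qquad (0 \leq j < 2g).$$
It follows that $\nu_j(U_i^c) \leq (2g+1)\beta$ for all $i$ and $j$. Hence $\nu_j(U_*^c) \leq 2g(2g+1)\beta$, where $U_* := \bigcap_i U_i$. On a component $W \in U_*$, the map $\Phi_\p(X_\p)\xi$ equals $\Phi_\p(\Fr)\circ \xi = 0$. So only $U_*^c$ contributes to $d(\Psi_\p(X_\p)\xi)$, and \eqref{Psi} gives
\[d\big(\Psi_\p(X_\p)\xi\big)^{1/2} \leq \sum_{j=0}^{2g} |\psi_j|\,p^{j/2}\,\nu_j(U_*^c)^{1/2} \leq 4^g \big(2g(2g+1)\beta\big)^{1/2}. \qedhere\]
\end{proof}

\section{Proof of Theorem \ref{ThmKer}}\label{SecKer}

\subsection{Setup} We keep the notation of Section \ref{SecHodge}. For a set $S$ of primes, write $c(S) := \sum_{\p \in S} c_\p$. By \eqref{diverge}, at least one of $c(\mc{P}_{\rm ur})$ and $c(\mc{P}_{\rm ram})$ is infinite. We reach a contradiction in each case.

Once a finite set $S$ has been chosen, $B_m$ denotes the set of monomials $\prod_{\p \in S} X_\p^{j_\p}$ with $0 \leq j_\p < m$. We always take $m$ so large that $|B_{m+2g}| \leq 2|B_m|$. If $j \leq 2g$, $v \in B_{j+1}$ and $\varphi \geq 0$, then
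\begin{equation}\label{shift}
\frac{1}{|B_m|}\sum_{t \in B_m} \varphi(vt) \leq \frac{2}{|B_{m+j}|}\sum_{t' \in B_{m+j}} \varphi(t').
\end{equation}
All expectations $\EE$ below are finite weighted sums, whose weights are fixed before the polarization is chosen.

\subsection{The unramified case} Assume that $c(\mc{P}_{\rm ur}) = \infty$, and let $T$ be large. Choose a finite set $S \subset \mc{P}_{\rm ur}$ with $c(S) \geq T$ and with $p \geq T$ for all $\p \in S$. Take $\Xi = B_{m+2g}$.

Choose $t \in B_m$ uniformly at random and, independently, $\p \in S$ with probability $c_\p/c(S)$. Put
$$\eta := \big(1 - \Psi_\p(X_\p)\big)\,t.$$
By \eqref{Psi} and the triangle inequality, $\hh(\eta) \leq 16^gH/T$. Lemma \ref{LemEnergy} gives a polarization with
$$\frac{1}{|B_{m+2g}|}\sum_{t' \in B_{m+2g}} E(t') + T\,\EE\big[E(\eta)\big] \leq C_1 := 2(1 + 16^g)H + 1.$$
By \eqref{shift}, for $0 \leq j \leq 2g$ we have
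$$\EE\bigg[\frac{e_\p(X_\p^jt)}{c_\p}\bigg] \leq \frac{2}{c(S)\,|B_{m+2g}|}\sum_{t' \in B_{m+2g}}\ \sum_{\p \in S} e_\p(t') \leq \frac{2C_1}{T}.$$
Hence some pair $(t,\p)$ satisfies
$$E(\eta) + \sum_{j=0}^{2g} \frac{e_\p(X_\p^jt)}{c_\p} \leq \frac{(4g+3)\,C_1}{T}.$$
The constant $C_1$ does not depend on $T$. For $T$ large we therefore have $E(\eta) < \rho$ and, by Lemma \ref{LemRel} (ii),
$$d(t - \eta) = d\big(\Psi_\p(X_\p)t\big) \leq d(t)/4.$$
Since $t$ is moving, this contradicts Lemma \ref{LemLower}.

\subsection{The ramified case} Assume now that $c(\mc{P}_{\rm ram}) = \infty$. For $\p \in \mc{P}_{\rm ram}$ put $\xi_\p := 1 - X_\p$, so that $\hh(\xi_\p) \leq 4H$.

\subsubsection{A telescoping sum} Given $\p_1, \ldots, \p_k \in \mc{P}_{\rm ram}$, define
\begin{equation}\label{eta}
\omega_i := \prod_{j > i} \frac{1 + X_{\p_j}}{2} \quad (0 \leq i \leq k), \qquad \eta_i := \xi_{\p_i}\,\omega_i \quad (1 \leq i \leq k).
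\end{equation}
The parallelogram law, applied to $\omega_i$ and $X_{\p_i}\omega_i$, gives $\hh(\eta_i) = 4\hh(\omega_i) - 4\hh(\omega_{i-1})$. Since $\omega_k = 1$, we obtain
\begin{equation}\label{telescope}
\sum_{i=1}^k \hh(\eta_i) \leq 4H.
\end{equation}

We first deduce that $\xi_\p$ is moving for all but finitely many $\p \in \mc{P}_{\rm ram}$. Suppose that $\xi_\p$ is constant, with value $Q_\p$. Then $Q_\p \neq 0$, because $\gamma_{\p,n}P_n \neq P_n$. Moreover, $Q_\p$ reduces to the origin above $\q$ and, by Lemma \ref{LemCong}, above $\p$. A torsion point with this property has order a power of $q$ and a power of $p$, so it is zero. Thus $Q_\p$ is not a torsion point, and $\hh(Q_\p) \geq c_0$ by Theorem \ref{ThmBS}.

If there were infinitely many such primes, then for any $k$ we could choose $\p_1, \ldots, \p_k$ among them with $\p_j$ unramified in $K(Q_{\p_i})$ for all $i<j$. The inertia element $\gamma_{\p_j,n}$ would fix $Q_{\p_i}$, so that $\hh(\eta_i) = \hh(Q_{\p_i}) \geq c_0$. For large $k$ this contradicts \eqref{telescope}.

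\subsubsection{Choice of the polarization} Put $C_2 := 16H+1$ and fix an integer $k > 3C_2/\rho$. Let $T$ be large in terms of $k$, $H$ and $\kappa$. Choose disjoint finite sets $S_1, \ldots, S_k \subset \mc{P}_{\rm ram}$, with $c(S_j) \geq T$, such that $\xi_\p$ is moving for every $\p$ in their union $S$. Take
$$\Xi = \big\{t'\xi_\p \,:\, t' \in B_{m+1},\ \p \in S\big\}.$$

Choose $t \in B_m$ uniformly at random and $\p_j \in S_j$ with probability $c_{\p_j}/c(S_j)$, all independently. Define $\eta_i$ by \eqref{eta}, and put
$$Y := \sum_{i=1}^k E(t\eta_i), \qquad Y_i := \frac{1}{|B_{m+1}|}\sum_{t' \in B_{m+1}} E(t'\xi_{\p_i}).$$
By \eqref{telescope} and Lemma \ref{LemEnergy}, there is a polarization with
\begin{equation}\label{choice}
\EE[Y] + \frac{1}{k}\sum_{i=1}^k \EE[Y_i] \leq 2(4H + 4H) + 1 = C_2.
\end{equation}

\subsubsection{Conclusion} For $J \subset \{1, \ldots, k\}$ write $X_J := \prod_{j \in J} X_{\p_j}$, and consider
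$$Z := \sum_{1 \leq i<j \leq k}\ \ \sum_{J \subset \{i+1, \ldots, k\}} \frac{e_{\p_j}(tX_J\,\xi_{\p_i})}{c_{\p_j}}.$$
In each term we average first over $t$, using \eqref{shift}, and then over $\p_j$, which is independent of $\p_i$. This gives
$$\EE\bigg[\frac{e_{\p_j}(tX_J\,\xi_{\p_i})}{c_{\p_j}}\bigg] \leq \frac{2}{c(S_j)}\ \EE\bigg[\frac{1}{|B_{m+1}|}\sum_{t' \in B_{m+1}}\ \sum_{\p \in S_j} e_\p(t'\xi_{\p_i})\bigg] \leq \frac{2\,\EE[Y_i]}{T} \leq \frac{2kC_2}{T}.$$
Hence $\EE[Z] \leq 2^{k+1}k^3C_2/T$. Put $\theta := 1/(64k^2)$. If $T$ is large enough, \eqref{choice} and Markov's inequality provide a choice of $(t, \p_1, \ldots, \p_k)$ with
\begin{equation}\label{outcome}
Y \leq 3C_2 \qquad \text{and} \qquad Z \leq \theta/(4\kappa).
\end{equation}

Fix $i$. Put $\xi := t\,\xi_{\p_i}$, which is moving, and write $\|\cdot\| := d(\cdot)^{1/2}$. Let $J \subset \{i+1, \ldots, k\}$, and let $j>i$ with $j \notin J$. The energies at $\p_j$ of both $X_J\xi$ and $X_{J \cup \{j\}}\xi$ occur in $Z$, so Lemma \ref{LemRel} (i) gives
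$$\big\|X_{J \cup \{j\}}\xi - X_J\xi\big\| \leq \frac{1}{4k}\,\big\|X_J\xi\big\|.$$
By induction on $|J|$,
$$\big\|X_J\xi - \xi\big\| \leq \Big(\big(1 + \tfrac{1}{4k}\big)^{|J|} - 1\Big)\|\xi\| \leq \big(e^{1/4} - 1\big)\|\xi\| \leq \tfrac12\|\xi\|.$$
Now $t\eta_i$ is the average of the elements $X_J\xi$ over all $J \subset \{i+1, \ldots, k\}$. Thus $d(\xi - t\eta_i) \leq d(\xi)/4$, and Lemma \ref{LemLower} gives $E(t\eta_i) \geq \rho$. Summing over $i$, we get $Y \geq k\rho > 3C_2$. This contradicts \eqref{outcome} and proves Theorem \ref{ThmKer}.

\section{Proofs of Theorem \ref{ThmMain} and Corollaries \ref{CorCyc} and \ref{CorCurves}}

\subsection{Proof of Theorem \ref{ThmMain}} The choice of the auxiliary prime, and the device of lowering the level by a torsion point, are taken from \cite{AZ, Ba, BS}.

\subsubsection{Setup} We may replace $K$ by a finite extension $K'$, since $\Kab \subset (K')^{\rm ab}$. An isogeny induces an isomorphism on $A(\ov{K}) \otimes \Q$ and preserves boundedness of heights. We may therefore assume that $A$ is geometrically simple, with all its endomorphisms defined over $K$.

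By \cite[\S 5]{BS}, which relies on \cite{Za}, there are infinitely many primes $\q$ of degree one for which one of the following holds:
\begin{itemize}
\item[(a)] $A(\Kab)$ has no point of order $q$;
\item[(b)] $A$ has complex multiplication and ordinary reduction at $\q$.
\end{itemize}
Fix such a prime $\q \in \mc{P}$, and write $\tau_k = \tau_{\q,k}$ and $\sigma = \sigma_\q$. We shall use the following property.
\begin{itemize}
\item[$(*)$] If $k \geq 0$ and $Q \in A(\Kab)$ is a torsion point that reduces to the origin above $\q$, then $Q = (1 - \tau_k)Q'$ for some torsion point $Q' \in A(\Kab)$.
\end{itemize}
Indeed, the order of $Q$ is a power of $q$, so $Q=0$ in case (a). In case (b), all torsion points of $A$ are defined over $\Kab$. Fix a place above $\q$. By ordinarity, the torsion points in the kernel of reduction form a module over the local inertia group isomorphic to $\mu_{q^\infty}^{\,g}$. On it $\tau_k$ acts as multiplication by some $u \in \Z_q^\times$ with $u \neq 1$. This module is divisible, so $1 - \tau_k$ is surjective on it.

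\subsubsection{Bounding the level} By Theorem \ref{ThmKer}, the set
$$\Sigma := \big\{Q \in \Lambda(\q, c_\q) \,:\, \hh(Q) \leq 4H\big\}$$
is finite. Let $k_0$ be the largest level at $\q$ of a point of $\Sigma$. Let $P \in A(\Kab)$ satisfy $\hh(P) \leq H$. After adding a torsion point of $A(\Kab)$, we may assume that its level $k$ at $\q$ is as small as possible. We claim that $k \leq k_0$.

Suppose that $k > k_0$, and put $Q := (1 - \tau_{k-1})P$. By Lemma \ref{LemCong} (ii), the points $\iota P$ and $\iota\tau_{k-1}P$ have the same reduction modulo the ideal $\{|x| \leq e^{-c_\q}\}$, for every $\iota$. Hence $Q \in \Sigma$, and $\tau_{k-1}$ fixes $Q$. It follows that $\tau_{k-1}^jP = P - jQ$ for all $j \geq 0$. The orbit of $P$ is finite, so $Q$ is a torsion point. By $(*)$, there is a torsion point $Q' \in A(\Kab)$ such that $\tau_{k-1}$ fixes $P - Q'$. This contradicts the minimality of $k$.

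\subsubsection{Points of bounded level} Let $P$ have level at most $k_0$ and $\hh(P) \leq H$. For every $\iota$, the reduction of $\iota\,\Phi_\q(\sigma)P$ is the image under $\Phi_\q(\Fr) = 0$ of the reduction of $\iota P$. Since $\Q_q^{\rm ur}(\mu_{q^{k_0}})$ has ramification index at most $q^{k_0}$, we get
$$\Phi_\q(\sigma)P \in \Lambda\big(\q,\ q^{-k_0}\log q\big).$$
The height of this point is bounded in terms of $H$ and $\Phi_\q$. By Theorem \ref{ThmKer}, it lies in a finite set that does not depend on $P$. Finally, $\Phi_\q(\sigma)$ is injective on $A(\Kab) \otimes \Q$, because every vector is fixed by a power of $\sigma$ and no root of $\Phi_\q$ is a root of unity. So the image of $P$ in $A(\Kab) \otimes \Q$ lies in a finite set. This proves Theorem \ref{ThmMain}.

\subsection{Proof of Corollary \ref{CorCyc}} The torsion subgroup of $A(\Kcyc)$ is finite, by a theorem of Ribet \cite{Ri}. Under the stated hypothesis, the torsion subgroup of $A(\Kab)$ is finite, by a theorem of Zarhin \cite{Za}. Now apply Theorem \ref{ThmMain}.

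\subsection{Proof of Corollary \ref{CorCurves}} If $Y$ has positive genus, it embeds in its Jacobian over a finite extension of $K$, and Corollary \ref{CorCyc} applies. If $Y$ has genus zero, it becomes isomorphic to $\PP^1$ over $\Kcyc$, since every Brauer class of $K$ is split by a cyclotomic extension. The roots of unity then give infinitely many points of bounded height.

\section{Sharpness of Theorem \ref{ThmMain} and Corollary \ref{CorCyc}}

Three examples mark the limits of our results.

\smallskip

First, the words ``modulo torsion'' cannot be removed from Theorem \ref{ThmMain}. If $A$ has complex multiplication over $K$, then all its torsion points lie in $A(\Kab)$.

\smallskip

Second, Theorem \ref{ThmMain} fails for the multiplicative group, although the analogue of Theorem \ref{ThmBS} holds there \cite{AD, AZ}. As $\zeta$ runs over the roots of unity, the numbers $2 + \zeta$ have Weil height at most $\log 3$. They have infinitely many different absolute values, and so they represent infinitely many classes modulo torsion.

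\smallskip

Third, Corollary \ref{CorCyc} fails for points of degree at most two over $\Kcyc$. On an elliptic curve $y^2 = x^3 + bx + c$, the points whose $x$-coordinate is a root of unity form an infinite set of bounded height.

\appendix
\section{Two auxiliary lemmas}\label{App}

The first lemma uses the notation of \S\ref{SecGal}.

\begin{lemma}[cf. \cite{AD, AZ, BS}]\label{LemCong}
Let $\p \in \mc{P}$, let $P \in A(\Kab)$ have level at most $k$ at $\p$, and let $\iota: \Kab \to \C_p$ be a $K$-embedding.
\begin{itemize}
\item[(i)] If $k=0$, then $\lambda_\p^{(p)}(\iota P, \iota\sigma_\p P) \geq \log p = p\,c_\p$.
\item[(ii)] If $k \geq 1$, then $\lambda_\p^{(1)}(\iota P, \iota\tau_{\p,k-1}P) \geq c_\p$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $p^k$-th root of unity. We may take normalized coordinates of $\iota P$ in $\Z_p^{\rm ur}[\zeta]$, the ring of integers of $\Q_p^{\rm ur}(\zeta)$. Let $\sigma$ and $\tau$ be the local automorphisms that induce $\sigma_\p$ and $\tau_{\p,k-1}$. If $k=0$, then $\sigma\alpha \equiv \alpha^p \pmod{p}$ for all $\alpha \in \Z_p^{\rm ur}$, which gives (i). If $k \geq 1$, then $\tau$ fixes $\Z_p^{\rm ur}$ and $\zeta^p$, so $\tau\zeta/\zeta$ is a $p$-th root of unity. Hence $|\tau\alpha - \alpha| \leq p^{-1/(p-1)}$ for all $\alpha \in \Z_p^{\rm ur}[\zeta]$, which gives (ii).
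\end{proof}

The second lemma depends on the following theorem of Ikoma \cite[Theorem 6.4]{Ik}, which we state as in \cite[\S 2]{QY}. Let $\ov{\mc{M}}$ be a Hermitian line bundle on a normal projective arithmetic variety $\mc{V}$ of dimension $r+1$. Suppose that $\pi^*\ov{\mc{M}} \cdot \ov{D}^{\,r} \geq 0$ for every birational morphism $\pi: \mc{V}' \to \mc{V}$, with $\mc{V}'$ normal, projective and generically smooth, and every ample Hermitian line bundle $\ov{D}$ on $\mc{V}'$. Then $\ov{\mc{M}}$ is pseudo-effective, that is, its sum with any big Hermitian $\Q$-line bundle is big.

\begin{lemma}[cf. \cite{Bal, QY}]\label{LemDual}
Let $V$ be an integral projective variety over $K$ of dimension $r \geq 1$. Let $z_n \in V(\ov{K})$, defined for almost all $n$, have bounded height, and assume that each proper closed subset of $V$ misses $z_n$ for almost all $n$. Let $\ov{M}$ be an integrable adelic line bundle on $V$, and put $c := \lim_n h_{\ov{M}}(z_n)$. For every $\varepsilon>0$ there is a polarization of $V$ such that, in the notation of \eqref{pairings}, $\ell(\ov{M}) \leq c + 3\varepsilon$.
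\end{lemma}

\begin{proof}
After lifting the points to the normalization, we may assume that $V$ is normal. An adelic metric is a uniform limit of model metrics that agree with it outside a finite set of places. So there is a Hermitian $\Q$-line bundle $\ov{\mc{M}}$ on a normal model $\mc{V}$ of $V$, with generic fibre $M$, such that $|h_{\ov{\mc{M}}} - h_{\ov{M}}| \leq \varepsilon$ and $|\ell(\ov{\mc{M}}) - \ell(\ov{M})| \leq \varepsilon$ for every polarization.

Rescale the archimedean metrics of $\ov{\mc{M}}$ by a constant so as to lower all heights by $c + 2\varepsilon$, and call the result $\ov{\mc{M}}_1$. This lowers $\ell$ by the same amount. Note that
\begin{equation}\label{negative}
\lim_n h_{\ov{\mc{M}}_1}(z_n) \leq -\varepsilon.
\end{equation}

Suppose that the conclusion fails. Then $\ell(\ov{\mc{M}}_1) \geq 0$ for every polarization, and $\ov{\mc{M}}_1$ is pseudo-effective by Ikoma's theorem. Fix a big Hermitian line bundle $\ov{\mc{B}}$ on $\mc{V}$. For each rational $s>0$, a positive multiple of $\ov{\mc{M}}_1 + s\ov{\mc{B}}$ has a non-zero integral section of supremum norm at most $1$. Its height function is non-negative outside the divisor of that section. Hence
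$$h_{\ov{\mc{M}}_1}(z_n) + s\,h_{\ov{\mc{B}}}(z_n) \geq 0 \quad \text{for almost all } n.$$
Since $h_{\ov{\mc{B}}}(z_n)$ is bounded, this contradicts \eqref{negative} when $s$ is small.
\end{proof}

\end{document}
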